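\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\vec}[1]{\mathbf{#1}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fM}{\mathfrak{M}}
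\newcommand{\Ki}{K_\infty}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Algebraic points of fixed degree on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^{n-1}$ be a smooth complete intersection of $R$ hypersurfaces of degree $k\geq 2$ over a number field $E$, where $n$ exceeds an explicit bound of Birch type depending only on $R$ and $k$. For every $e$ with $2\leq e\leq n-Rk-2$, we prove an asymptotic formula for the number of points of $X$ of degree $e$ over $E$ and bounded height. The leading constant is the sum of the Peyre constants of $X$ over all extensions of degree $e$. This gives the growth predicted by Manin's conjecture for the symmetric power $\Sym^eX$. The range of $e$ is optimal whenever $X$ contains a line over $E$. The result applies to quadrics in at least $9$ variables and to cubics in at least $18$ variables. The main ingredients are an upper bound from the circle method that is uniform in the number field, and a count of the ideal lattices that are too skew for the circle method.
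\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}
Let $E\subset\Qbar$ be a number field, and let $F_1,\dots,F_R\in\cO_E[x_1,\dots,x_n]$ be forms of degree $k\geq 2$, where $R\geq1$. Suppose that their Jacobian matrix has rank $R$ at each of their nonzero common zeros in $\Qbar^n$, so that they define a smooth complete intersection $X\subset\PP^{n-1}$. In this paper, we count the points of $X$ that have a given degree over $E$ and bounded height.

For a number field $K$ and a point $x=(x_1:\dots:x_n)\in\PP^{n-1}(K)$, let
\[
H_K(x):=\frac{1}{\Nm(x_1\cO_K+\dots+x_n\cO_K)}\prod_{\sigma:K\to\CC}\max_i|\sigma x_i|
\]
be the usual height relative to $K$. We write $E(x)$ for the field generated over $E$ by the ratios of the coordinates of $x$, and put $H(x):=H_{E(x)}(x)$. Our counting function is
\[
N(e,B):=\#\left\{x\in X(\Qbar):[E(x):E]=e,\ H(x)\leq B\right\}.
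\]
It is finite by Northcott's theorem. Throughout the paper, we set
\[
m:=Rk,\qquad A:=R(R+1)(k-1),
\]
and we assume that
\begin{equation}\label{range}
n>\max\left(2^{k-1}A+R,\ 4A\right).
\end{equation}
For a quadric, cubic or quartic hypersurface, this means $n\geq 9$, $n\geq 18$ or $n\geq 50$, respectively.

Over a single finite extension $K$ of $E$, the answer is known. Loughran~\cite[Theorem 1.2]{Loughran} deduced from the work of Skinner~\cite{Skinner} (see also~\cite{FM}) that if $n>2^{k-1}A+R$, then
\begin{equation}\label{fixedfield}
N(K,B):=\#\left\{x\in X(K):H_K(x)\leq B\right\}=(c_K+o(1))B^{n-m}
\end{equation}
as $B\to\infty$. Here $c_K=0$ if $X$ has no adelic point over $K$. Otherwise $c_K$ is positive, and it is the constant predicted by Peyre~\cite{Peyre}. The error in~\eqref{fixedfield} depends on $K$ in an unspecified way, and the number of fields that contribute to $N(e,B)$ grows with $B$. We prove that the formulas~\eqref{fixedfield} may nevertheless be added up.

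\begin{theorem}[Points of fixed degree]\label{main}
Suppose that~\eqref{range} holds and that $2\leq e\leq n-m-2$. Then the series
\[
c(X,e):=\sum_{\substack{E\subset K\subset\Qbar\\ [K:E]=e}}c_K
\]
converges, and
\begin{equation}\label{asymptotic}
N(e,B)=\left(c(X,e)+o(1)\right)B^{n-m}\qquad\text{as }B\to\infty.
\end{equation}
\end{theorem}

\begin{remark}
The constant $c(X,e)$ is positive exactly when $X$ has an adelic point over some extension of degree $e$. In particular, it is positive if $X(E)\neq\emptyset$. Condition~\eqref{range} involves neither $e$ nor $E$, and for $k\geq 3$ it is the hypothesis of~\eqref{fixedfield} itself.
\end{remark}

One motivation for Theorem~\ref{main} is Manin's conjecture for the symmetric power $\Sym^eX=X^e/S_e$, a singular Fano variety of Picard rank one. Its $E$-points are the effective zero-cycles of degree $e$ on $X$. The cycles that are sums of two nonzero effective cycles over $E$ form a thin set. We call the others \emph{prime}; they are the Galois orbits of the points $x$ of degree $e$. The map $X^e\to\Sym^eX$ is unramified in codimension one, and so $H(x)^{n-m}$ is an anticanonical height of the orbit of $x$. Manin's conjecture then predicts linear growth.

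\begin{corollary}\label{sym}
Suppose that the conditions of Theorem~\ref{main} hold and that $X(E)\neq\emptyset$.
\begin{enumerate}[(i)]
\item The number of prime cycles in $(\Sym^eX)(E)$ of anticanonical height at most $B$ is asymptotic to $e^{-1}c(X,e)B$.
\item For each $K\subset\Qbar$ of degree $e$ over $E$, the proportion of the points counted by $N(e,B)$ that have $E(x)=K$ tends to the positive limit $c_K/c(X,e)$. These limits add up to $1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Each prime cycle consists of $e$ points of the same height, which gives (i). If $x\in X(L)$ with $E\subset L\subsetneq K$, then $H_K(x)=H_L(x)^{[K:L]}$. Applying~\eqref{fixedfield} to the finitely many such $L$, we see that these points contribute $O_K(B^{(n-m)/2})$ to $N(K,B)$. Hence
\begin{equation}\label{primitive}
\#\left\{x\in X(\Qbar):E(x)=K,\ H(x)\leq B\right\}=(c_K+o(1))B^{n-m},
\end{equation}
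and (ii) follows from Theorem~\ref{main}.
\end{proof}
Note that the derivation of~\eqref{primitive} used only~\eqref{fixedfield}, so it is valid for every finite extension $K$ of $E$.

\subsection{Method of proof}
Let $\Delta_K$ be the absolute value of the discriminant of $K$ over $\QQ$. In view of~\eqref{primitive}, the task is to show that fields of large discriminant contribute little. We deduce Theorem~\ref{main} from the following estimates.

\begin{theorem}\label{uniform}
Suppose that~\eqref{range} holds, and let $e\geq2$ and $\varepsilon>0$.
\begin{enumerate}[(i)]
\item If $[K:E]=e$ and $B\geq\Delta_K$, then
\[
N(K,B)\ll B^{n-m}\Delta_K^{A+\frac{R-n}{2}+\varepsilon}.
\]
\item If $e\leq n-m-2$, then there is $\delta>0$ such that, for all $B,D\geq 1$,
\[
\#\left\{x\in X(\Qbar):[E(x):E]=e,\ H(x)\leq B,\ \Delta_{E(x)}\geq D\right\}\ll B^{n-m}\left(D^{-1/5}+B^{-\delta}\right).
\]
\end{enumerate}
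The implied constants depend only on $E$, $F_1,\dots,F_R$, $e$ and $\varepsilon$.
\end{theorem}

A point of height at most $B$ over $K$ is represented by a bounded vector whose coordinates lie in a rescaled fractional ideal $\Lambda\subset K\otimes\RR$ of norm $1/B$. If $\Delta_K\leq B$, then all successive minima of $\Lambda$ are bounded. In that case we run the method of Birch~\cite{Birch} and Skinner~\cite{Skinner} on $\Lambda$ itself, without choosing an integral basis. We lose a power of $\Delta_K$ whose exponent is independent of both $n$ and $e$, and we gain $\Delta_K^{-n/2}$ from the covolume of $\Lambda^n$. This is why the hypothesis~\eqref{range} is free of $e$.

If $\Delta_K>B$, we discard the equations of $X$. When nearly all minima of $\Lambda$ are bounded, duality shows that $\Lambda$ has few points in a bounded ball. Otherwise we give up summing over fields by discriminant, and recover the pair $(K,\Lambda)$ from the minimal polynomials of two ratios of short vectors. This last step produces a term $B^{e+1+\varepsilon}$, which is the reason for the condition $e\leq n-m-2$. The next proposition shows that this condition cannot be relaxed.

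\begin{proposition}\label{optimality}
Suppose that~\eqref{range} holds, that $X$ contains a line defined over $E$, and that $e\geq n-m-1$. Then the conclusion of Theorem~\ref{main} is false.
\end{proposition}
\begin{proof}
Masser and Vaaler~\cite{MV} proved that the number of points of $\PP^1$ with degree $e$ over $E$ and $H\leq B$ is asymptotic to a positive multiple of $B^{e+1}$. By Schanuel's theorem~\cite{Schanuel}, only $O_K(B^2)$ of them lie in a given field $K$. A linear parametrization of the line changes heights by a bounded factor, and $e+1\geq n-m>2$. Together with~\eqref{primitive}, this gives a constant $c>0$ such that
\[
\liminf_{B\to\infty}\frac{N(e,B)}{B^{n-m}}\geq c+\sum_{K\in\mathcal K}c_K
\]
for every finite set $\mathcal K$ of extensions of degree $e$. Thus either the series $c(X,e)$ diverges or~\eqref{asymptotic} fails.
\end{proof}

\begin{remark}
Proposition~\ref{optimality} applies, for example, to the hypersurface $x_1^k-x_2^k+x_3^k-x_4^k+x_5^k+\dots+x_n^k=0$. We do not determine the asymptotics of $N(e,B)$ for $e\geq n-m-1$, and we do not give a rate of convergence in~\eqref{asymptotic}.
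\end{remark}

\subsection{Comparison with other results}
For projective space, the problem of counting points of fixed degree was taken up by Schmidt. He gave general upper and lower bounds~\cite{SchmidtI}, and asymptotic formulas for quadratic points over $\QQ$~\cite{SchmidtII}. Gao~\cite{Gao} obtained the asymptotic formula for $\PP^{n-1}$ over $\QQ$ when $3\leq e\leq n-2$; this upper limit is ours with $m=0$. Masser and Vaaler~\cite{MV} treated $\PP^1$. Widmer~\cite{Widmer,WidmerLinear} treated projective spaces and linear varieties of large dimension over any number field, and further cases are due to Guignard~\cite{Guignard}. The use of successive minima of ideals, and of the subfields generated by short vectors, goes back to these works of Schmidt, Gao and Widmer.

Much less is known for nonlinear varieties. Le Rudulier~\cite{LeRudulier} counted quadratic points on $\PP^1\times\PP^1$. Balestrieri, Destagnol, Lyczak, Park and Rome~\cite{BDLPR} set up the problem for quadratic points on weak Fano varieties over $\QQ$, and solved it for a family of non-split quadric surfaces. They also proved that the sum of the Tamagawa numbers over quadratic fields converges in dimension greater than $3$. They point out in~\cite[\S1]{BDLPR} that the missing input in general is a point count that is uniform in the field, and that the existing versions of the circle method over number fields do not supply one. Theorem~\ref{uniform} provides the required uniformity for complete intersections. To our knowledge, formula~\eqref{asymptotic} was not known for any $X$ as above with $c(X,e)>0$, even when $X$ is a quadric and $e=2$.

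\subsection{Outline of the paper}
In Section~\ref{lattices}, we reduce the problem to counting vectors in ideal lattices. In Section~\ref{circle}, we bound the exponential sums attached to such a lattice and treat the fields with $\Delta_K\leq B$. Sections~\ref{large} and~\ref{skew} handle the remaining fields, according to the number of bounded successive minima. The estimates are combined in Section~\ref{final}.

\subsection{Summary of notations}
\begin{itemize}
\item $K$ is a number field, $s:=[K:\QQ]$, $\Delta:=\Delta_K$, and $\fd$ is the different of $K$ over $\QQ$; when $[K:E]=e$, the degree $s=e[E:\QQ]$ is fixed;
\item $\Ki:=K\otimes_\QQ\RR$, and each of the $s$ embeddings $\sigma:K\to\CC$ is extended to $\Ki$;
\item for $y\in\Ki$, $|y|:=\max_\sigma|\sigma y|$, $\Nm y:=\prod_\sigma|\sigma y|$ and $\Tr y:=\sum_\sigma\sigma y$;
\item $\psi(y):=\exp(2\pi i\Tr y)$;
\item for $\vec y,\vec z\in\Ki^n$, $|\vec y|:=\max_i|y_i|$ and $\vec y\cdot\vec z:=\sum_iy_iz_i$;
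\item volumes in $\Ki$ come from the quadratic form $\sum_\sigma|\sigma y|^2$, so that $\cO_K$ has covolume $\Delta^{1/2}$;
\item the \emph{dyadic type} of $y\in\Ki^\times$ is the tuple $(\lfloor\log_2|\sigma y|\rfloor)_\sigma$;
\item implied constants may depend on $E$, $F_1,\dots,F_R$, $e$ and $\varepsilon$, but not on $K$, $B$ or the lattice.
\end{itemize}
We often use the following consequences of~\eqref{range} and of the definitions of $m$ and $A$:
\begin{equation}\label{numerics}
A\geq m\geq 2R\geq 2,\qquad n\geq 4A+1\geq 4m+1.
\end{equation}

\section{Heights and ideal lattices}\label{lattices}
In this section, we show that the points of height at most $B$ over $K$ come from bounded vectors in a short list of lattices.

\begin{definition}[Ideal lattice]
An \emph{ideal lattice} of $K$ is a subset $\Lambda=u\fa$ of $\Ki$, where $u\in\Ki^\times$ and $\fa$ is a nonzero fractional ideal. Its \emph{norm} is $\Nm\Lambda:=\Nm u\Nm\fa$, so that its covolume is $\Delta^{1/2}\Nm\Lambda$.
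\end{definition}
For $i\in\ZZ$, we put $\Lambda_i:=u^i\fa^i$, and we reserve the notation $\Lambda^n$ for the Cartesian power. The dual of $\Lambda$ under the trace form is the ideal lattice $\Lambda^*=\Lambda_{-1}\fd^{-1}$, of norm $(\Delta\Nm\Lambda)^{-1}$. Every nonzero $v\in\Lambda$ is invertible in $\Ki$, and
\begin{equation}\label{normalform}
\Lambda=v\fc^{-1}\quad\text{for an integral ideal $\fc$ with}\quad\Nm\fc=\Nm v/\Nm\Lambda.
\end{equation}
Ratios of nonzero elements of $\Lambda$ lie in $K$. A nonzero vector $\vec y\in\Lambda^n$ therefore \emph{represents} a point of $\PP^{n-1}(K)$. When $K\supset E$, this point is on $X$ if and only if $F_1(\vec y)=\dots=F_R(\vec y)=0$.

\begin{proposition}\label{family}
For each $K$ of degree $s$ and each $B\geq1$, there is a set $\cL(K,B)$ of $O_{s,\varepsilon}(\Delta^{1/2+\varepsilon})$ ideal lattices of norm $1/B$ with the following property. Every $x\in\PP^{n-1}(K)$ with $H_K(x)\leq B$ is represented by some $\vec y\in\Lambda^n$ with $\Lambda\in\cL(K,B)$ and $|\vec y|\leq2$.
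\end{proposition}

We first recall some geometry of numbers; see~\cite[Chapter VIII]{Cassels} and~\cite[Chapter 3]{TV}. If a lattice in a normed space of dimension $N$ has successive minima $\mu_1\leq\dots\leq\mu_N$, then the number of its points of norm at most $\rho$ is
\begin{equation}\label{count}
\asymp_N\prod_{i=1}^N\max(1,\rho/\mu_i).
\end{equation}
For an ideal lattice $\Lambda$, we denote the successive minima with respect to $|\cdot|$ by $\lambda_1\leq\dots\leq\lambda_s$, and we let
\[
W(\Lambda,\rho):=\#\{y\in\Lambda:|y|\leq\rho\}.
\]
We also use the divisor bound: a field of degree $s$ has $O_{s,\varepsilon}(a^\varepsilon)$ integral ideals of norm $a$.

\begin{lemma}\label{minima}
Let $\Lambda$ be an ideal lattice of norm $1/B$, where $B>0$. The following hold, with constants depending only on $s$:
\begin{enumerate}[(i)]
\item $\lambda_1\geq B^{-1/s}$ and $W(\Lambda,\rho)\ll 1+B\rho^s$;
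\item $\lambda_1\cdots\lambda_s\asymp\Delta^{1/2}/B$ and $\lambda_s\ll(\Delta/B)^{1/s}$;
\item if $B\rho^s\geq\Delta$, then $W(\Lambda,\rho)\ll B\rho^s\Delta^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{normalform}, a nonzero $v\in\Lambda$ has $|v|^s\geq\Nm v\geq1/B$. With~\eqref{count}, this gives (i). The first part of (ii) is Minkowski's second theorem. The lattice $\Lambda^*$ has norm $B/\Delta$, so its first minimum is at least $(B/\Delta)^{1/s}$. It is isometric, by complex conjugation, to the Euclidean dual of $\Lambda$. The second part of (ii) thus follows from Mahler's transference inequality $\lambda_s(\Lambda)\lambda_1(\Lambda^*)\ll1$. In (iii), we have $\rho\gg\lambda_s$ by (ii), and so $W(\Lambda,\rho)\ll\rho^s/(\lambda_1\cdots\lambda_s)$ by~\eqref{count}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{family}]
In each ideal lattice of norm $1/B$, choose a shortest nonzero vector $v$, and write the lattice as $v\fc^{-1}$. By Lemma~\ref{minima}(ii), the $s$ numbers $B^{1/s}|\sigma v|$ are $O(\Delta^{1/(2s)})$. Their product is $\Nm\fc\geq1$. Hence $\Nm\fc\ll\Delta^{1/2}$, and each of these numbers is $\gg\Delta^{-1/2}$. There are therefore $O(\Delta^{1/2+\varepsilon})$ possibilities for the pair consisting of $\fc$ and the dyadic type of $v$. We let $\cL(K,B)$ contain one lattice for each pair that occurs.

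Given $x$ with $H_K(x)\leq B$, let $\fa$ be the ideal generated by its coordinates $x_i$, and define $u\in\Ki^\times$ by
\[
\sigma u:=\frac{(H_K(x)/B)^{1/s}}{\max_i|\sigma x_i|}.
\]
Then $u\fa$ has norm $1/B$, and $|ux_i|\leq1$ for all $i$. Write $u\fa=v\fc^{-1}$ as above, and let $\Lambda=v'\fc^{-1}$ be the member of $\cL(K,B)$ with the same pair. Since $|v'/v|\leq2$, the vector with coordinates $(v'/v)ux_i$ has the required properties.
\end{proof}

\section{The circle method on an ideal lattice}\label{circle}
In this section, $K$ is an extension of $E$ of degree $e$, we assume that $\Delta\leq B$, and $\Lambda$ is an ideal lattice of norm $1/B$. We bound
\[
N(\Lambda):=\#\left\{\vec y\in\Lambda^n:|\vec y|\leq2,\ F_1(\vec y)=\dots=F_R(\vec y)=0\right\}.
\]
\begin{proposition}\label{circlebound}
With the notation as above,
\[
N(\Lambda)\ll B^{n-m}\Delta^{A+\frac{R-1-n}{2}}.
\]
\end{proposition}

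Fix a smooth function $w:\Ki^n\to[0,1]$ that equals $1$ for $|\vec y|\leq2$ and vanishes for $|\vec y|\geq3$. We choose it to depend only on the signature of $K$. Let $\TT:=\Ki/\Lambda_k^*$, and equip $\TT^R$ with its Haar probability measure. For $\bal\in\TT^R$, define
\[
S(\bal):=\sum_{\vec y\in\Lambda^n}w(\vec y)\psi\left(\alpha_1F_1(\vec y)+\dots+\alpha_RF_R(\vec y)\right).
\]
Since $F_l(\vec y)\in\Lambda_k$, orthogonality of characters gives
\begin{equation}\label{orthogonality}
N(\Lambda)\leq\int_{\TT^R}|S(\bal)|\,d\bal.
\end{equation}
Let $V:=B\Delta^{-1/2}$ be the reciprocal of the covolume of $\Lambda$. By Lemma~\ref{minima}(iii), we have $S(\bal)\ll V^n$.

\subsection{The major arcs}
Put $b:=R(k-1)$, and let $C\geq1$ be a sufficiently large constant depending only on the forms $F_l$. For a parameter $Z$ with $\Delta\leq Z\leq B$, put
\[
\eta:=(Z/B)^{1/s}\leq 1.
\]
We let $\fM(Z)$ be the set of $\bal\in\TT^R$ for which there is a nonzero $q\in\Lambda_b$ with $|q|\leq C\eta^b$ such that every $q\alpha_l$ is within distance $C\eta^b$ of the lattice $\Lambda_{k-b}^*$. The definition makes sense because $q\Lambda_k^*\subset\Lambda_{k-b}^*$.

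\begin{lemma}\label{measure}
The measure of $\fM(Z)$ is $O(Z^AB^{-m}\Delta^{(R-1)/2})$.
\end{lemma}
\begin{proof}
The lattice $\Lambda_b$ has norm $B^{-b}$, and $B^b\eta^{bs}=Z^b\geq\Delta$. By Lemma~\ref{minima}(iii), there are $O(Z^b\Delta^{-1/2})$ choices of $q$. For each of them, multiplication by $q$ is a continuous surjective homomorphism $\TT\to\Ki/\Lambda_{k-b}^*$, and so it carries the Haar probability measure to the Haar probability measure. The covolume of $\Lambda_{k-b}^*$ is $B^{k-b}\Delta^{-1/2}$. The condition on each $\alpha_l$ therefore defines a subset of $\TT$ of measure
\[
\ll\eta^{bs}B^{b-k}\Delta^{1/2}=Z^bB^{-k}\Delta^{1/2}.
\]
The lemma follows, since $b(R+1)=A$ and $Rk=m$.
\end{proof}

\subsection{Bounds on the exponential sum $S(\bal)$}
The next lemma is Davenport's shrinking lemma~\cite[Chapter 12]{Davenport} for the lattice $\Lambda^n$. We give the proof because the uniformity of the constant is essential.

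\begin{lemma}\label{shrinking}
Let $G$ be a symmetric $n\times n$ matrix over $\Ki$. For $\rho,t>0$, let $N_G(\rho,t)$ be the number of pairs $(\vec y,\vec a)\in\Lambda^n\times(\Lambda^*)^n$ with $|\vec y|\leq\rho$ and $|G\vec y-\vec a|\leq t$. If $0<\zeta\leq1$, then
\[
N_G(\rho,t)\ll_{s,n}(1+\rho t)^{sn/2}\zeta^{-sn}N_G(\zeta\rho,\zeta t).
\]
\end{lemma}
\begin{proof}
The vectors $(\vec y,G\vec y-\vec a)$ form a lattice in $\Ki^n\times\Ki^n$. Let $\mu_1\leq\dots\leq\mu_{2sn}$ be its successive minima for the norm $\max(|\vec y|/\rho,|\vec z|/t)$ of $(\vec y,\vec z)$. The non-degenerate alternating form
\[
\omega\left((\vec y,\vec z),(\vec y',\vec z')\right):=\Tr(\vec y\cdot\vec z'-\vec y'\cdot\vec z)
\]
takes integer values on this lattice, because $G$ is symmetric. It cannot vanish identically on a subspace of dimension $sn+1$. Hence $\rho t\mu_{sn+1}^2\gg1$. By~\eqref{count},
\[
N_G(\rho,t)\ll(1+\rho t)^{sn/2}\prod_{i\leq sn}\max(1,1/\mu_i)\leq(1+\rho t)^{sn/2}\zeta^{-sn}\prod_{i\leq sn}\max(1,\zeta/\mu_i),
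\]
and the last product is $O(N_G(\zeta\rho,\zeta t))$, again by~\eqref{count}.
\end{proof}

\begin{lemma}\label{weyl}
Let $\beta:=(n-R)/2^{k-1}$. If $\Delta\leq Z\leq B$ and $\bal\notin\fM(Z)$, then
\[
S(\bal)\ll V^n(Z/\Delta)^{-\beta}.
\]
\end{lemma}
\begin{proof}
Choose a representative of $\bal$ in $\Ki^R$. For $\vec h=(\vec h_1,\dots,\vec h_{k-1})$, define
\[
\Gamma_{il}(\vec h):=\partial_{x_i}\partial_{\vec h_1}\cdots\partial_{\vec h_{k-1}}F_l,\qquad\xi_i(\vec h):=\sum_{l=1}^R\Gamma_{il}(\vec h)\alpha_l,
\]
where $\partial_{\vec h_j}$ is the derivative in the direction $\vec h_j$. Each $\Gamma_{il}$ is a multilinear form with coefficients in $\cO_E$. Let $\mathcal H$ be the set of vectors in $\Lambda^n$ of norm at most $6$, so that $\#\mathcal H\ll V^n$. Weyl differencing $k-1$ times gives
\[
|S(\bal)|^{2^{k-1}}\leq(\#\mathcal H)^{2^{k-1}-k}\sum_{\vec h\in\mathcal H^{k-1}}\Big|\sum_{\vec y\in\Lambda^n}w_{\vec h}(\vec y)\psi(\bxi(\vec h)\cdot\vec y)\Big|,
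\]
where $w_{\vec h}$ is the product of the translates of $w$ by the subset sums of the $\vec h_j$. The support and the derivatives of $w_{\vec h}$ are bounded uniformly. By Poisson summation, the inner sum is
\[
\ll V^n\sum_{\vec a\in(\Lambda^*)^n}\left(1+|\bxi(\vec h)-\vec a|\right)^{-2sn}.
\]

Let $\cN(\rho,t)$ be the number of tuples $(\vec h,\vec a)$ with $\vec h_j\in\Lambda^n$, $\vec a\in(\Lambda^*)^n$, all $|\vec h_j|\leq\rho$, and $|\bxi(\vec h)-\vec a|\leq t$. When all but one of the $\vec h_j$ are fixed, $\bxi(\vec h)$ is a symmetric matrix times the remaining one. Lemma~\ref{shrinking} with $\zeta=1/t$ gives $\cN(6,t)\ll t^{3sn/2}\cN(6,1)$ for $t\geq1$. Applying the lemma with $\zeta=\eta$ to $\vec h_1,\dots,\vec h_{k-1}$ in turn gives
\[
\cN(6,1)\ll\eta^{-sn(k-1)}\cN(6\eta,\eta^{k-1}).
\]
We sum over dyadic values of $t$, and put $U:=\eta^sV=Z\Delta^{-1/2}$. The result is
\begin{equation}\label{differenced}
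\left(|S(\bal)|/V^n\right)^{2^{k-1}}\ll U^{-n(k-1)}\cN(6\eta,\eta^{k-1}).
\end{equation}

We claim that the $n\times R$ matrix $\Gamma(\vec h)$ has rank less than $R$ for every tuple counted on the right. Otherwise it has an $R\times R$ submatrix $\Gamma'$ whose determinant $q$ is nonzero. The entries of $\Gamma'$ lie in $\Lambda_{k-1}$ and are $O(\eta^{k-1})$, so $q\in\Lambda_b$ and $|q|\ll\eta^b$. Moreover, $|\Gamma'\bal-\vec a'|\leq\eta^{k-1}$ for some $\vec a'\in(\Lambda^*)^R$. Multiplying by the adjugate of $\Gamma'$, we find that each $q\alpha_l$ is within $O(\eta^b)$ of
\[
\Lambda_{(R-1)(k-1)}\Lambda^*=\Lambda_{b-k}\fd^{-1}=\Lambda_{k-b}^*.
\]
For $C$ large enough, this contradicts $\bal\notin\fM(Z)$, and the claim follows.

Let $\mathcal V\subset\mathbb A^{n(k-1)}$ be the cone on which $\Gamma$ has rank less than $R$. On the diagonal $\vec h_1=\dots=\vec h_{k-1}$, the matrix $\Gamma$ is $(k-1)!$ times the transpose of the Jacobian matrix. By the smoothness hypothesis, the $n(k-2)$ linear equations of the diagonal and the $R$ equations $F_l(\vec h_1)=0$ cut $\mathcal V$ down to the origin. Hence
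\[
\dim\mathcal V\leq n(k-2)+R.
\]
For any finite set $\mathcal S\subset\Qbar$, the number of points of $\mathcal V$ with all coordinates in $\mathcal S$ is $O_{\mathcal V}((\#\mathcal S)^{\dim\mathcal V})$; this follows from B\'ezout's theorem by slicing along the coordinates. Write $\Lambda=u\fa$, and take for $\mathcal S$ the set of $y/u$ with $y\in\Lambda$ and $|y|\leq6\eta$. It has $O(U)$ elements by Lemma~\ref{minima}(iii). Thus there are $O(U^{n(k-2)+R})$ possible $\vec h$. For each of them there are $O(1)$ possible $\vec a$, since the first minimum of $\Lambda^*$ is at least $(B/\Delta)^{1/s}\geq1$. Now~\eqref{differenced} gives $S(\bal)\ll V^nU^{-\beta}$, and $U\geq Z/\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{circlebound}]
Let $Z_i:=2^i\Delta$ for $0\leq i\leq I$, where $I$ is determined by $B/2<Z_I\leq B$. Every $\bal$ lies in $\fM(Z_0)$, or in $\fM(Z_{i+1})\setminus\fM(Z_i)$ for some $i<I$, or outside $\fM(Z_I)$. By~\eqref{orthogonality} and Lemmas~\ref{measure} and~\ref{weyl},
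\[
N(\Lambda)\ll V^nB^{-m}\Delta^{A+\frac{R-1}{2}}\sum_{i=0}^I2^{i(A-\beta)}+V^n(\Delta/B)^\beta.
\]
We have $\beta>A$ by~\eqref{range}. Hence the sum over $i$ is bounded, and $(\Delta/B)^\beta\leq(\Delta/B)^A\leq\Delta^AB^{-m}$. Substituting $V=B\Delta^{-1/2}$ completes the proof.
\end{proof}

\section{Fields of large discriminant}\label{large}
From now on, we assume that $2\leq e\leq n-m-2$. To each $x\in\PP^{n-1}(\Qbar)$ of degree $e$ over $E$ with $H(x)\leq B$, we attach the field $K=E(x)$ and one lattice $\Lambda\in\cL(K,B)$ as in Proposition~\ref{family}. Let $r=r(\Lambda)$ be the number of indices $i$ with $\lambda_i\leq2$. We call $\Lambda$ \emph{skew} if
\begin{equation}\label{skewdef}
\frac rs<1-\frac mn.
\end{equation}
In this section, we treat the lattices that are not skew. We need the following theorem of Schmidt~\cite{SchmidtFields}:
\begin{equation}\label{fields}
\#\left\{K\subset\Qbar:K\supset E,\ [K:E]=e,\ \Delta_K\leq D\right\}\ll_{E,e}D^{\frac{e+2}{4}}.
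\end{equation}

\begin{proposition}\label{largebound}
The number of points $x$ as above for which $\Delta_K>B$ and $\Lambda$ is not skew is $O(B^{n-m-1/5})$.
\end{proposition}
\begin{proof}
By~\eqref{count} and Lemma~\ref{minima}(ii),
\[
W(\Lambda,2)\ll\prod_{i\leq r}\lambda_i^{-1}\ll\frac{B}{\Delta^{1/2}}\prod_{i>r}\lambda_i\ll\frac{B}{\Delta^{1/2}}\left(\frac\Delta B\right)^{1-\frac rs}\leq\frac{B}{\Delta^{1/2}}\left(\frac\Delta B\right)^{\frac mn}.
\]
Each such lattice therefore accounts for at most $W(\Lambda,2)^n\ll B^{n-m}\Delta^{m-n/2}$ points. By Proposition~\ref{family} and~\eqref{fields}, the fields with $D<\Delta\leq2D$, where $D\geq B$, contribute
\[
\ll B^{n-m}D^{m-\frac n2+\frac{e+4}{4}+\varepsilon}.
\]
Since $e\leq n-m-2$, it follows from~\eqref{numerics} that
\[
m-\frac n2+\frac{e+4}{4}\leq\frac{3m+2-n}{4}\leq-\frac14.
\]
We conclude by summing over $D=2^iB$ with $i\geq0$.
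\end{proof}

\section{Skew lattices}\label{skew}
In this section, we bound the number of points whose lattice is skew, with no condition on the discriminant.

\begin{proposition}\label{skewbound}
There is $\delta>0$ such that the number of points $x\in\PP^{n-1}(\Qbar)$ with degree $e$ over $E$, height $H(x)\leq B$, and skew lattice $\Lambda$ is $O(B^{n-m-\delta})$.
\end{proposition}

We begin with a count of algebraic numbers that is uniform in the ground field. It is a variant of Schmidt's upper bound~\cite{SchmidtI}, with an extra parameter $\rho$.

\begin{lemma}\label{generators}
Let $L$ be a number field of degree $l$, let $g\geq1$ be an integer, and let $\rho,Y\geq1$. Consider the pairs $(\theta,\fc)$ in which $\theta\in\Qbar$ has degree $g$ over $L$, $\fc$ is a nonzero integral ideal of $L(\theta)$, $\theta\in\fc^{-1}$, and
\begin{equation}\label{twisted}
\Nm\fc\prod_{\sigma:L(\theta)\to\CC}\max(\rho,|\sigma\theta|)\leq Y^{lg}.
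\end{equation}
Their number is $O_{l,g,\varepsilon}\big(Y^\varepsilon(Y\rho^{-1/2})^{lg(g+1)}\big)$.
\end{lemma}
\begin{proof}
There are no pairs unless $\rho\leq Y$. Let $\fn\subset\cO_L$ be the relative norm of $\fc$. Then $\Nm\fn=\Nm\fc\leq(Y/\rho)^{lg}$. For an embedding $\tau$ of $L$, let $M_\tau$ be the product of the $g$ factors in~\eqref{twisted} for which $\sigma$ extends $\tau$. Let $u\in L_\infty^\times$ be the element such that $\tau u$ is the power of $2$ with $\tau u\leq M_\tau<2\tau u$. Since $1\leq M_\tau\leq Y^{lg}$, there are $O(Y^{lg+\varepsilon}\rho^{-lg})$ possibilities for $(\fn,u)$. Fix one of them.

Let $b_1,\dots,b_g\in L$ be the elementary symmetric functions of the conjugates of $\theta$ over $L$. Both $1$ and $\theta$ lie in $\fc^{-1}$. Hence, in a Galois closure, each monomial in $b_i$ lies in the product of the $g$ conjugates of $\fc^{-1}$, and so $b_i\in\fn^{-1}$. We also have $|\tau b_i|\leq\binom gi\rho^{-(g-i)}M_\tau$. Thus $b_i/u$ is an element of size $O(\rho^{-(g-i)})$ in the ideal lattice $u^{-1}\fn^{-1}$, whose norm is at least $Y^{-lg}$ by~\eqref{twisted}. By Lemma~\ref{minima}(i), the number of choices for $b_i$ is
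\[
\ll1+Y^{lg}\rho^{-l(g-i)}\ll Y^{lg}\rho^{-l(g-i)}.
\]
The $b_i$ leave at most $g$ choices for $\theta$. Then there are $O(Y^\varepsilon)$ choices for $\fc$, as its norm is known. The total is
\[
\ll Y^{2\varepsilon}\prod_{i=0}^gY^{lg}\rho^{-l(g-i)}=Y^{2\varepsilon}\left(Y\rho^{-1/2}\right)^{lg(g+1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{skewbound}]
Put $P:=B^{1/s}$. Given $x$, choose $\QQ$-linearly independent vectors $v_1,\dots,v_s\in\Lambda$ with $|v_i|=\lambda_i$. Write $\Lambda=v_1\fc^{-1}$ as in~\eqref{normalform}, and let $\theta_i:=v_i/v_1\in\fc^{-1}$. Every element of $\Lambda$ of size at most $2$ lies in the $\QQ$-span of $v_1,\dots,v_r$. Since $E(x)=K$, it follows that $E(\theta_1,\dots,\theta_r)=K$. Let $j$ be the least index with $E(\theta_1,\dots,\theta_j)=K$. Then $2\leq j\leq r$, because $\theta_1=1$. Define
\[
L:=E(\theta_1,\dots,\theta_{j-1}),\qquad d:=[L:E],\qquad g:=[K:L]=e/d\geq2.
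\]
We have $K=L(\theta_j)$. The elements $\theta_1,\dots,\theta_{j-1}$ of $L$ are linearly independent over $\QQ$, and so
\begin{equation}\label{jbound}
j-1\leq[L:\QQ]=s/g.
\end{equation}
Let $S$ and $T$ be the powers of $2$ with $S\leq2/\lambda_1<2S$ and $T\leq2/\lambda_j<2T$. By Lemma~\ref{minima}(i),
\begin{equation}\label{triangle}
1\leq T\leq S\leq2P.
\end{equation}
There are $O(B^\varepsilon)$ possibilities for $(r,j,d,S,T)$, and we fix one of them. Put
\[
\rho:=S/T,\qquad M:=B(ST)^{-s/2}.
\]

We first count the pairs $(K,\fc)$. Let $v$ be an integer combination of $v_1,\dots,v_j$ with bounded coefficients, and let $\theta=v/v_1$. Both $\rho|v_1|$ and $|v|$ are $O(1/T)$. Since $\Nm\fc=B\Nm v_1$, we obtain
\begin{equation}\label{heightbound}
\Nm\fc\prod_{\sigma:K\to\CC}\max(\rho,|\sigma\theta|)=B\prod_{\sigma:K\to\CC}\max(\rho|\sigma v_1|,|\sigma v|)\leq Y^s,
\end{equation}
where $Y\geq 1$ is a suitable constant multiple of $P/T$. Note that $(Y\rho^{-1/2})^s\asymp M$.

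If $d=1$, then $L=E$. Suppose that $d\geq2$. The integer combinations of $\theta_1,\dots,\theta_{j-1}$ that do not generate $L$ over $E$ have their coefficient vectors in a union of at most $d^2$ proper subspaces. Hence $L=E(\theta')$ for some combination $\theta'$ with bounded coefficients. Let $\fc':=(\cO_L+\theta'\cO_L)^{-1}$ be its denominator. Then $\fc'\cO_K$ divides $\fc$, so $(\Nm\fc')^g\leq\Nm\fc$. Taking $g$th roots in~\eqref{heightbound}, we see that $(\theta',\fc')$ satisfies the conditions of Lemma~\ref{generators} with ground field $E$ and degree $d$. Since $[E:\QQ]d=s/g$, there are $O(B^\varepsilon M^{(d+1)/g})$ possible fields $L$.

For each $L$, we apply Lemma~\ref{generators} with ground field $L$ and degree $g$. By~\eqref{heightbound}, there are $O(B^\varepsilon M^{g+1})$ possible pairs $(\theta_j,\fc)$. Therefore the number of pairs $(K,\fc)$ is $O(B^{2\varepsilon}M^\gamma)$, where
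\[
\gamma:=\begin{cases}e+1&\text{if }d=1,\\ g+1+(d+1)/g&\text{if }d\geq2.\end{cases}
\]
In both cases $\gamma\leq e+1$. Indeed, for $d,g\geq2$ we have $d+1\leq4(d-1)\leq g^2(d-1)$, which is the required inequality.

Next we count the points with given $(K,\fc)$. As $|v_1|\leq2$ and $\Nm v_1\geq1/B$, there are $O(B^\varepsilon)$ possible dyadic types of $v_1$. Fix one of them, together with one lattice $\Lambda'=v_1'\fc^{-1}$ that gives rise to all the data fixed so far. If $\Lambda=v_1\fc^{-1}$ has the same data, then multiplication by $v_1'/v_1$ maps $\Lambda$ onto $\Lambda'$ and at most doubles sizes. All the points in question are thus represented by vectors of size at most $4$ in $(\Lambda')^n$. By~\eqref{count}, their number is at most
\[
W(\Lambda',4)^n\ll\left(S^{j-1}T^{r-j+1}\right)^n.
\]

It remains to show that, for some $\delta'>0$,
\[
\Phi(S,T):=\left(B(ST)^{-s/2}\right)^\gamma S^{n(j-1)}T^{n(r-j+1)}\ll B^{n-m-\delta'}.
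\]
The logarithm of $\Phi$ is an affine function of $(\log S,\log T)$. So its maximum on the region~\eqref{triangle} is attained at one of the three vertices.
\begin{enumerate}[(i)]
\item At $(S,T)=(1,1)$, we have $\Phi=B^\gamma$, and $\gamma\leq e+1\leq n-m-1$.
\item At $(S,T)=(2P,2P)$, we have $\Phi\asymp B^{nr/s}$, and $nr/s\leq n-m-1/s$ by~\eqref{skewdef}.
\item At $(S,T)=(2P,1)$, we have $\Phi\ll B^{\gamma/2+n/g}$ by~\eqref{jbound}. If $g\geq3$, then
\[
n-m-\frac\gamma2-\frac ng\geq n-m-\frac{n-m-1}{2}-\frac n3=\frac{n-3m+3}{6}\geq1
\]
by~\eqref{numerics}. If $g=2$, then $\gamma\leq3+\frac{e+2}{4}\leq3+\frac{n-m}{4}$, and~\eqref{numerics} gives
\[
n-m-\frac\gamma2-\frac n2\geq\frac{3n-7m-12}{8}\geq\frac{5m-9}{8}\geq\frac18.
\]
\end{enumerate}
We may therefore take $\delta'=\min(1/8,1/s)$, and the proposition holds for any $\delta<\delta'$.
\end{proof}

\section{Proof of the main theorem}\label{final}
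We now combine Propositions~\ref{circlebound}, \ref{largebound} and~\ref{skewbound}.

\begin{proof}[Proof of Theorem~\ref{uniform}]
If $B\geq\Delta_K$, then Propositions~\ref{family} and~\ref{circlebound} give
\[
N(K,B)\leq\sum_{\Lambda\in\cL(K,B)}N(\Lambda)\ll B^{n-m}\Delta_K^{A+\frac{R-n}{2}+\varepsilon}.
\]
Neither proposition requires an upper bound on $e$, so this proves (i).

Suppose now that $e\leq n-m-2$. By~\eqref{numerics},
\[
A+\frac{R-n}{2}+\frac{e+2}{4}\leq\frac{4A+2R-m-n}{4}\leq-\frac14.
\]
Applying~\eqref{fields} on dyadic ranges, we obtain, for small $\varepsilon$,
\begin{equation}\label{tail}
\sum_{\substack{[K:E]=e\\ \Delta_K\geq D}}\Delta_K^{A+\frac{R-n}{2}+\varepsilon}\ll D^{-1/5}.
\end{equation}
By (i), the points of $X$ with $D\leq\Delta_{E(x)}\leq B$ therefore number $O(B^{n-m}D^{-1/5})$. Every point with $\Delta_{E(x)}>B$ is counted in Proposition~\ref{largebound} or in Proposition~\ref{skewbound}. This proves (ii).
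\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Letting $B\to\infty$ in Theorem~\ref{uniform}(i) and using~\eqref{fixedfield}, we find that
\[
c_K\ll\Delta_K^{A+\frac{R-n}{2}+\varepsilon}.
\]
By~\eqref{tail}, the series $c(X,e)$ converges, and its terms with $\Delta_K\geq D$ add up to $O(D^{-1/5})$.

Fix $D\geq1$. We apply~\eqref{primitive} to each of the finitely many fields of degree $e$ over $E$ with $\Delta_K<D$, and Theorem~\ref{uniform}(ii) to all the others. This gives
\[
\limsup_{B\to\infty}\left|\frac{N(e,B)}{B^{n-m}}-c(X,e)\right|\ll D^{-1/5}.
\]
The implied constant does not depend on $D$, and~\eqref{asymptotic} follows on letting $D\to\infty$.
\end{proof}

\end{document}
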